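# Bass–Serre rigidity for amalgamated free products of hyperfinite II$_1$ factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a free product of $k$ hyperfinite II$_1$ factors amalgamated over a common singular masa. We prove that $M$ determines $k$. For $k\ge3$, it determines the whole decomposition up to unitary conjugacy and has trivial fundamental group. This answers a question of Kunnawalkam Elayavalli and Patchell. The main tool applies to every tracial amalgamated free product over an amenable algebra. It is a noncommutative form of the fact that an amenable group acting on a tree with unbounded orbits has at most two invariant ends.

## 1. Introduction

The free product of $k$ hyperfinite II$_1$ factors is $L(\mathbb F_k)$ [Dy]. By a result announced by OpenAI in October 2026, it does not depend on $k\ge2$; see [Sh] for a proof. We show that the opposite happens when one amalgamates over a singular masa.

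### The problem and earlier results

Let
$$G_k=(\mathbb Z\wr\mathbb Z)*_{\mathbb Z}\cdots*_{\mathbb Z}(\mathbb Z\wr\mathbb Z)$$
be the free product of $k$ lamplighter groups amalgamated over the acting group. The factors $L(G_k)$ are strongly solid and are not free group factors [Ho, Io].

Kunnawalkam Elayavalli and Patchell [KEP] proved that $A=L(\mathbb Z)$ lies in exactly $k$ maximal amenable subalgebras of $L(G_k)$ that are factors. This distinguishes the *inclusions* $A\subset L(G_k)$. They asked, as "a key open question, in the spirit of the free group factor problem", whether the *factors* $L(G_k)$ are isomorphic for different $k$. To our knowledge, no two of them had been distinguished.

The difficulty is to recognize $A$ inside $L(G_k)$. The Kurosh and Bass–Serre type theorems [Oz, IPP, CH, HU, CI] and the uniqueness theorems for Cartan subalgebras [PV, Io, Va2] locate a subalgebra through relative property (T), a nonamenable relative commutant, or a nonamenable normalizer. None of these is available in a strongly solid factor with the Haagerup property, such as $L(G_k)$.

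Amenable absorption theorems [BC, BH, ACFI] concern subalgebras already known to meet a vertex algebra or a subgroup algebra. The solution of the Peterson–Thom conjecture [Hay, BeC, BoC] treats arbitrary amenable subalgebras of free group factors. It rests on $1$-bounded entropy, which vanishes for $L(G_k)$.

### Results

Throughout, $M=*_A(M_i)_{i\in I}$ is a tracial amalgamated free product with separable predual, and $2\le|I|\le\aleph_0$. Put $M_i^\circ=\{x\in M_i:E_A(x)=0\}$. Call the decomposition **admissible** if each $M_i$ is a hyperfinite II$_1$ factor different from $A$, and one of the following holds.

- **(S)** $A$ is a singular masa in every $M_i$.
- **(M)** $A$ is diffuse and mixing in every $M_i$. That is, $\|E_A(xa_ny)\|_2\to0$ for all $x,y\in M_i^\circ$ and all bounded weakly null sequences $a_n\in A$.

**Theorem A.** *Let $M=*_A(M_i)_{i\in I}$ and $N=*_B(N_j)_{j\in J}$ be admissible, and let $\varphi:N\to M^t$ be an isomorphism, where $t>0$.*

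1. *$|I|=|J|$.*
2. *If $|I|\ge3$, there are nonzero projections $e\in B$ and $p\in A$, a bijection $\sigma:J\to I$, and an isomorphism $eNe\to pMp$ carrying $eBe$ onto $pAp$ and each $eN_je$ onto $pM_{\sigma(j)}p$.*
3. *If $|I|\ge3$ and $A,B$ are abelian, then $t=1$. Moreover, there are a unitary $u\in M$ and a bijection $\sigma:J\to I$ such that*
$$u\varphi(B)u^*=A,\qquad u\varphi(N_j)u^*=M_{\sigma(j)}\quad(j\in J).$$

Conversely, isomorphisms $N_j\to M_{\sigma(j)}$ that restrict to the same isomorphism $B\to A$ extend to the amalgamated free products. So part 3 classifies these factors, and describes all their automorphisms, in terms of the inclusions $A\subset M_i$.

An infinite almost malnormal subgroup gives a mixing inclusion. Theorem A therefore applies to all amalgams of icc amenable groups over a common infinite, proper, almost malnormal subgroup. In particular:

**Corollary B.** *The factors $L(G_k)$, $2\le k\le\infty$, are pairwise non-isomorphic, even after amplification. For $k\ge3$ they have trivial fundamental group.*

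The main step is a structure theorem in which the algebras $M_i$ are arbitrary. We write $\prec$ for Popa's intertwining relation.

**Theorem C.** *Let $M=*_A(M_i)_{i\in I}$ with $A$ amenable. Let $q\in M$ be a nonzero projection, and let $B\subset qMq$ be amenable, with $B'\cap qMq\subset B$ and $B\not\prec_M M_i$ for all $i$. There are amenable von Neumann algebras $L_+,L_-,L$ between $B$ and $qMq$ with the following properties.*

- *(a) $L_+\cap L_-$ is the fixed point algebra of an automorphism $\gamma$ of $L$ with $\gamma^2=\mathrm{id}$.*
- *(b) If $B\subset Q\subset qMq$ and $Q$ is amenable, then $q$ is a sum of at most four central projections $y$ of $B$ such that each $yQy$ is contained in $L_+$, $L_-$ or $L$.*

One should think of $L_\pm$ as the stabilizers of two ends of the Bass–Serre tree, and of $L$ as the stabilizer of the unordered pair.

When $|I|=2$ we recover the number of factors, but we do not prove that the decomposition is unique. Our invariant is also a variant of the one proposed in [KEP], which we do not compute: we count maximal amenable subfactors that intersect pairwise in the same subalgebra.

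### Method

For measured equivalence relations, an argument going back to Adams [Ad] bounds the number of invariant ends. Three distinct ends have a median vertex, and this gives an invariant measure on vertices. That argument uses a product of three measures, which has no counterpart for noncommuting operator-valued measures. A related problem for representations of free groups is the Kuhn–Steger duplicity conjecture. Hebisch, Kuhn and Steger [HKS] prove duplicity under a finite trace condition, and their work suggested the form of Proposition 4.2.

We use an operator $T$ that records the lines joining pairs of ends. It need not have finite trace. However, it is a limit of finite-trace operators whose failure to be invariant under a natural shift is uniformly bounded (Lemma 3.3). A polar decomposition turns this bound into a $B$-invariant operator of finite trace over $A$ (Lemma 3.4). This operator plays the role of the median, and it must vanish.

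## 2. Preliminaries

We use the equivalence of amenability, injectivity and hyperfiniteness [Co]. We write $\rho(y)\xi=\xi y$ and $P^\perp=1-P$.

### Traces and bases

Let $D$ be a tracial von Neumann algebra. The commutant of $D$ on a normal left $D$-module has a canonical faithful normal semifinite trace $\operatorname{Tr}_D$. It satisfies $\operatorname{Tr}_D(S^*S)=\operatorname{Tr}_D(SS^*)$ for $D$-linear maps $S$ between modules.

Let $D\subset M$, with Jones projection $e_D$, and let $\mathcal X\subset M$ be a right $D$-submodule. A countable family $(w)$ in $\mathcal X$ is a *frame* if $\sum_w we_Dw^*$ is the projection onto $\overline{\mathcal X}\subset L^2M$. It is a *basis* if, in addition, each $E_D(w^*w)$ is a projection and $E_D(w^*w')=0$ for $w\ne w'$. Bases exist by the Gram–Schmidt procedure, normalizing only on spectral projections bounded away from $0$.

If $(w)$ is a frame, $F$ is the projection onto $\overline{\mathcal X^*}$, and $d\in B(L^2M)_+$ commutes with the left action of $D$, then
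$$\operatorname{Tr}_D(FdF)=\sum_w\langle dw^*,w^*\rangle .\tag{2.1}$$
Operators on $L^2(M)q$ are extended by zero to $L^2M$ when we apply this formula.

### Intertwining

For $B\subset qMq$ and $D\subset M$, the relation $B\prec_M D$ means that the following equivalent conditions hold [Po2, Section 2].

- Some nonzero positive operator on $L^2(M)q$ commutes with $D$ and $\rho(B)$ and has finite $\operatorname{Tr}_D$.
- No sequence $u_n\in\mathcal U(B)$ satisfies $\|E_D(xu_ny)\|_2\to0$ for all $x,y\in M$.
- There are projections $e\in B$ and $r\in D$, a unital normal $*$-homomorphism $\theta:eBe\to rDr$, and a nonzero partial isometry $v\in rMe$ with $vb=\theta(b)v$ for $b\in eBe$.

### The algebra of the tree

Let $M_{\rm alg}$ be the $*$-algebra generated by the $M_i$. A *reduced word* is a product $x_1\cdots x_n$ with $n\ge1$, $x_r\in M_{i_r}^\circ$ and $i_r\ne i_{r+1}$. Let $F_{i,n}$ project $L^2M$ onto the closed span of the reduced words of length $n$ that begin in $M_i$. Put $F_i=\sum_nF_{i,n}$, so that $e_A+\sum_iF_i=1$. Define
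$$\mathcal A=C^*(M_{\rm alg},F_i:i\in I)\subset B(L^2M).$$
This is the analogue of the crossed product of the compactified Bass–Serre tree; compare [Has].

In a unital representation $\pi$ of $\mathcal A$ on $\mathcal H$, we write $P_i=\pi(F_i)$ and omit $\pi$ on $M_{\rm alg}$. The $P_i$ are mutually orthogonal, commute with $A$, and satisfy
$$P_i^\perp xP_i^\perp=E_A(x)P_i^\perp\qquad(x\in M_i),\tag{2.2}$$
because the $F_i$ do. By induction on the length,
$$xP_j^\perp\mathcal H\subset P_i\mathcal H\quad\text{for reduced words }x\text{ that begin in }M_i\text{ and end in }M_j.\tag{2.3}$$
In particular, if $x$ is reduced and ends in $M_l$, then $F_ixF_l^\perp$ is $0$ or $xF_l^\perp$. It follows that $M_{\rm alg}+\sum_i\operatorname{span}M_{\rm alg}F_iM_{\rm alg}$ is a $*$-algebra, and so it is dense in $\mathcal A$.

### Invariant completely positive maps

Fix a nonzero projection $q\in M$ and put $H=L^2(M)q$. For $u\in\mathcal U(qMq)$, define $R_u:H\to L^2M$ by $R_u\xi=\xi u$. Let $\mathcal C$ be the point-weak$^*$ closed convex hull of the maps
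$$B(L^2M)\to B(H),\qquad S\mapsto R_u^*SR_u.$$
Its elements are unital, completely positive and $M$-bimodular. For $Q\subset qMq$, let $\mathcal C^Q$ consist of those maps whose range commutes with $\rho(Q)$.

If $Q$ is amenable, then $\mathcal C^Q\neq\varnothing$. To see this, average over the unitary groups of an increasing generating sequence of finite-dimensional subalgebras of $Q$, and take a cluster point.

For $\Phi\in\mathcal C$, the restriction $\Phi|_{\mathcal A}$ is determined by the operators $\Phi(F_i)$. Hence $\{\Phi|_{\mathcal A}:\Phi\in\mathcal C^Q\}$ is compact and metrizable.

Let $\Psi:\mathcal A\to B(H)$ be unital and completely positive, with $\Psi(x)=x$ on $M_{\rm alg}$. Define the von Neumann algebra
$$\operatorname{Stab}(\Psi)=\{x\in qMq:\rho(x)\in\Psi(\mathcal A)'\}.$$
Let $\Psi=\iota^*\pi(\cdot)\iota$ be the minimal Stinespring dilation. The isometry $\iota$ is $M_{\rm alg}$-linear. We use two theorems of Arveson [Ar, Theorems 1.3.1 and 1.4.2].

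- **Lifting.** There is a normal $*$-anti-isomorphism $x\mapsto\tilde x$ from $\operatorname{Stab}(\Psi)$ onto $\pi(\mathcal A)'\cap\{\iota\iota^*\}'$, determined by $\tilde x\iota=\iota\rho(x)$.
- **Radon–Nikodym.** A completely positive map dominated, in the completely positive order, by a multiple of $\Psi$ equals $\iota^*h\pi(\cdot)\iota$ for a unique positive $h\in\pi(\mathcal A)'$.

## 3. The shift and the polar decomposition lemma

In this section $A$ and $B\subset qMq$ are amenable, and $B\not\prec_M M_i$ for all $i$. In particular, $B\not\prec_M A$. Fix $\Phi\in\mathcal C^B$, and let $(\pi,\mathcal H,\iota)$ be the minimal dilation of $\Phi|_{\mathcal A}$. Write
$$\Pi=\iota\iota^*,\qquad \mathcal N=\pi(\mathcal A)',\qquad \mathcal N_B=\mathcal N\cap\tilde B',$$
where $\tilde B\subset\mathcal N$ is the lift of $B$. The projection $\Pi$ commutes with $M_{\rm alg}$ and $\tilde B$.

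**Lemma 3.1.** *We have $\sum_iP_i=1$, and $A$ acts normally on $\mathcal H$. For each $i$, the map $x\otimes\eta\mapsto x\eta$ identifies $L^2(M_i)\otimes_AP_i^\perp\mathcal H$ with $\mathcal H$.*

*Proof.* Add an index $0$, and put $M_0=A$ and $P_0=1-\sum_{i\in I}P_i$. Call a vector *elementary* if it has the form $xP_j\iota\xi$, where $\xi\in H$, $j\in I\cup\{0\}$, and $x$ is $1$ or a reduced word not ending in $M_j$. When $j=0$, every reduced word is allowed.

Let $\mathcal H'$ be the closed span of the elementary vectors. It contains $\iota H$, and it is invariant under $A$. By (2.3), each elementary vector lies in the range of one $P_i$, so $\mathcal H'$ is invariant under all $P_i$. If a reduced word $x$ does end in $M_j$, then
$$xP_j\iota\xi=\iota x\xi-\sum_{l\ne j}xP_l\iota\xi\in\mathcal H'.$$
Thus $\mathcal H'$ is the closed span of the spaces $M_{\rm alg}P_j\iota H$, and it is $M_{\rm alg}$-invariant. By minimality, $\mathcal H'=\mathcal H$.

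For an elementary vector $\eta=xP_j\iota\xi$ and $a\in A$, repeated use of (2.2) gives
$$\langle a\eta,\eta\rangle=\langle P_j\iota E_A(x^*ax)\xi,\iota\xi\rangle .$$
This is normal in $a$, so $A$ acts normally. By (2.2), the map in the statement is isometric.

For $i\in I$, let $D_i$ project onto $(M_iP_i^\perp\mathcal H)^\perp$, and let $D_0=P_0$. It remains to show that every $D_i$ is zero. Each $D_i$ commutes with $M_i$ and satisfies $D_i\le P_i$. By (2.3), $D_iyD_i=0$ when $y$ is a reduced word that neither begins nor ends in $M_i$. Therefore
$$D_ixD_i=E_{M_i}(x)D_i\qquad(x\in M_{\rm alg}).$$
Let $(w)$ be a basis of the right $M_i$-module $M_{\rm alg}$. The operators $wD_i$ are then partial isometries with orthogonal ranges, and (2.1) gives
$$\operatorname{Tr}_{M_i}(\iota^*D_i\iota)=\sum_w\langle wD_iw^*\iota q,\iota q\rangle\le1 .$$
The operator $\iota^*D_i\iota$ commutes with $M_i$. It also commutes with $\rho(B)$, since $D_i\in\pi(\mathcal A)''$. As $B\not\prec_M M_i$, we get $D_i\iota=0$.

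Hence $D_i$ kills the vectors $P_i\iota\xi$. It kills all other elementary vectors by (2.3) and its definition. So $D_i=0$. ∎

Fix a basis $\mathcal B_i$ of each right $A$-module $M_i^\circ$. For an $A$-linear operator $Y$ on $P_i^\perp\mathcal H$, extended by zero, put
$$\Lambda_i(Y)=\sum_{m\in\mathcal B_i}mYm^*.$$
Under the identification of Lemma 3.1, this is $1\otimes Y$ on $L^2(M_i^\circ)\otimes_AP_i^\perp\mathcal H=P_i\mathcal H$. Thus $\Lambda_i$ is a normal $*$-homomorphism, $\Lambda_i(P_i^\perp)=P_i$, and $Y+\Lambda_i(Y)$ commutes with $M_i$.

Let $\mathcal D$ be the commutant of $A$ and all the $P_i$ on $\mathcal H$. The **shift** is the normal unital $*$-endomorphism
$$\alpha:\mathcal D\to\mathcal D,\qquad\alpha(Y)=\sum_i\Lambda_i(P_i^\perp Y).$$
An element $Y\in\mathcal D$ is fixed by $\alpha$ exactly when it commutes with every $M_i$. So the fixed point algebra is $\mathcal N$.

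Put $\alpha_n=\frac1n\sum_{r=0}^{n-1}\alpha^r$. A point-weak$^*$ cluster point of the maps $S\mapsto\alpha_n(\sum_iP_iSP_i)$ is a conditional expectation
$$\mathcal E:A'\cap B(\mathcal H)\to\mathcal N .$$
Since $A$ is amenable and acts normally, its commutant is injective. Hence $\mathcal N$ is injective.

**Lemma 3.2.** *If $\kappa:H\to\mathcal H$ is an $M_{\rm alg}$-linear isometry, then $\operatorname{Stab}(\kappa^*\pi(\cdot)\kappa)$ is amenable.*

*Proof.* Call this algebra $L$. Lifting embeds $\rho(L)$ in a corner of $\mathcal N$. This embedding has a unital completely positive left inverse: apply $n\mapsto\kappa^*n\kappa\in\rho(qMq)$, and then the trace-preserving expectation onto $\rho(L)$. So $L$ is injective. ∎

Write $\operatorname{Tr}=\operatorname{Tr}_A$, and define
$$T=\sum_jP_j\Pi P_j^\perp\Pi P_j\ \in\ \mathcal D\cap\tilde B'.$$

**Lemma 3.3.** *The operator $T$ is the strong limit of a net $T_\nu\in\mathcal D$ satisfying*
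$$0\le T_\nu\le1,\qquad\operatorname{Tr}(T_\nu)<\infty,\qquad|\operatorname{Tr}(T_\nu(Y-\alpha(Y)))|\le2\|Y\|\quad(Y\in\mathcal D).\tag{3.1}$$

*Proof.* The operators satisfying (3.1) form a convex set $\mathcal T$. It therefore suffices to show that $T$ is in its weak closure.

Let $\mathcal W_{i,n}$ be the family of reduced words of length $n$ that end in $M_i$ and have all their letters in the bases $\mathcal B_l$. Products of bases are frames for relative tensor products. So $\mathcal W_{i,n}$ is a frame for the span of all reduced words of length $n$ ending in $M_i$. By induction on $n$,
$$\alpha^n(Y)=\sum_i\sum_{w\in\mathcal W_{i,n}}wP_i^\perp Yw^*\qquad(Y\in\mathcal D_+).$$

Fix $u\in\mathcal U(qMq)$. The map $S=\iota R_u^*:L^2M\to\mathcal H$ is an $M_{\rm alg}$-linear contraction. Put $\zeta=S1$ and
$$K_n=\sum_{i\ne j}P_jSF_{i,n}S^*P_j\in\mathcal D_+ .$$
For $Y\in\mathcal D_+$, formula (2.1) gives
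$$\operatorname{Tr}(K_nY)=\sum_i\operatorname{Tr}(F_{i,n}S^*P_i^\perp YSF_{i,n})
=\sum_i\sum_{w\in\mathcal W_{i,n}}\langle P_i^\perp Yw^*\zeta,w^*\zeta\rangle
=\langle\alpha^n(Y)\zeta,\zeta\rangle .$$
So $K_n$ has finite trace, and the identity extends to all $Y\in\mathcal D$ by linearity. By telescoping,
$$\operatorname{Tr}\big((K_1+\dots+K_n)(Y-\alpha(Y))\big)=\langle(\alpha(Y)-\alpha^{n+1}(Y))\zeta,\zeta\rangle .$$
The sums $K_1+\dots+K_n$ increase to the contraction
$$\sum_jP_j\iota R_u^*(1-e_A-F_j)R_u\iota^*P_j .$$
They therefore lie in $\mathcal T$. Taking convex combinations over $u$ and limits, we see that the weak closure of $\mathcal T$ contains
$$\sum_jP_j\iota\Phi(1-e_A-F_j)\iota^*P_j.$$
This operator is $T$, because $\Phi(1-F_j)=\iota^*P_j^\perp\iota$ and $0\le\Phi(e_A)\le1-\sum_i\Phi(F_i)=0$. ∎

**Lemma 3.4.** *For every $h\in\mathcal N_B$ there is a contraction $v\in\mathcal N_B$ with $Th=v|Th|$.*

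*Proof.* Put $X=Th$ and $X_\nu=T_\nu h$. Take polar decompositions $X=U|X|$ and $X_\nu=U_\nu|X_\nu|$ in $\mathcal D$. The net $X_\nu$ is bounded and converges $*$-strongly to $X$. Hence
$$|X_\nu|^{1/2}\to|X|^{1/2},\qquad U_\nu|X_\nu|^{1/2}\to U|X|^{1/2}\quad\text{strongly}.\tag{3.2}$$
For the second limit, apply the continuous function $s\mapsto\operatorname{sgn}(s)|s|^{1/2}$ to $\left(\begin{smallmatrix}0&X_\nu\\X_\nu^*&0\end{smallmatrix}\right)$.

Since $\alpha(hY)=h\alpha(Y)$, inequality (3.1) gives
$$|\operatorname{Tr}((Y-\alpha(Y))X_\nu)|\le2\|h\|\|Y\|.$$
Fix $n$. Telescoping yields $|\operatorname{Tr}((Y-\alpha_n(Y))X_\nu)|\le n\|h\|\|Y\|$.

Put $V_\nu=\alpha_n(U_\nu)$, and write $\|W\|_{\rm Tr}^2=\operatorname{Tr}(W^*W)$. Since $V_\nu$ is a contraction,
$$\begin{aligned}
\|(U_\nu-V_\nu)|X_\nu|^{1/2}\|_{\rm Tr}^2
&\le2\operatorname{Tr}|X_\nu|-2\operatorname{Re}\operatorname{Tr}(V_\nu^*X_\nu)\\
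&=2\operatorname{Re}\operatorname{Tr}\big((U_\nu^*-\alpha_n(U_\nu^*))X_\nu\big)\le2n\|h\|.
\end{aligned}$$
Let $V$ be a weak$^*$ cluster point of $(V_\nu)$. We use (3.2), the normality of $\alpha$, and the weak$^*$ lower semicontinuity of $\|\cdot\|_{\rm Tr}$ to obtain
$$\|V\|\le1,\qquad\|V-\alpha(V)\|\le2/n,\qquad\|(U-V)|X|^{1/2}\|_{\rm Tr}^2\le2n\|h\|.\tag{3.3}$$

The set of $V\in\mathcal D$ satisfying (3.3) is convex and weak$^*$ compact. It is invariant under conjugation by $\mathcal U(\tilde B)$, since $\tilde B\subset\mathcal N$ commutes with $X$. As $B$ is hyperfinite, averaging shows that this set contains an element $V^{(n)}$ commuting with $\tilde B$.

Put $W=(U-V^{(n)})|X|^{1/2}$. The map $Wh^*\iota:H\to\mathcal H$ is $A$-$B$-bimodular and has finite $\|\cdot\|_{\rm Tr}$. Since $B\not\prec_M A$, it is zero. Both $W$ and $h^*$ commute with the $P_j$, so $Wh^*P_j\iota=0$ for all $j$. Hence $WX^*=Wh^*T=0$. As $W$ also vanishes on $\ker X$, we conclude that $W=0$.

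Thus $V^{(n)}|X|=X$ for all $n$. A weak$^*$ cluster point $v$ of $(V^{(n)})$ is fixed by $\alpha$, commutes with $\tilde B$, and satisfies $v|X|=X$. ∎

## 4. At most two ends

Keep the assumptions of Section 3, and assume also that $B'\cap qMq\subset B$. Let $Z$ be the center of $B$. We identify $Z$ with its right action on $H$ and with its lift to $\mathcal H$, and we write $1$ for its unit $q$. Then $Z$ is central in $\mathcal N_B$.

An $M_{\rm alg}$-$B$-bimodular operator on $H$ belongs to $Z$. Thus $\omega(n):=\iota^*n\iota$ lies in $Z$ for every $n\in\mathcal N_B$. We will use three observations.

- **(O1)** If $n\in\mathcal N$ and $n\iota=0$, then $n=0$. This is minimality of the dilation.
- **(O2)** If $n\in\mathcal N_B$ and $\Pi^\perp n\Pi=0$, then $n\in Z$. Indeed, $(n-\omega(n))\iota=0$.
- **(O3)** If $S$ commutes with $M_{\rm alg}$ and $P_j^\perp SP_j=0$ for all $j$, then $S\in\mathcal N$.

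**Proposition 4.1.** $\Pi^\perp\mathcal N_B\Pi^\perp=Z\Pi^\perp$.

*Proof.* **Step 1: a $*$-algebra.** Put
$$\mathcal R=\{c\in\mathcal N_B:\Pi c\in\mathcal N_B\Pi+\mathcal N_B\}.$$
This is a subalgebra of $\mathcal N_B$. We claim that $c\in\mathcal R$ if and only if $\Pi^\perp c\Pi^\perp\in Z\Pi^\perp$.

If $\Pi^\perp c\Pi^\perp=\beta\Pi^\perp$ with $\beta\in Z$, then $\Pi c=\omega(c)\Pi+(c-\beta)\Pi^\perp$. So $c\in\mathcal R$.

Conversely, suppose $\Pi c=b\Pi+n$ with $b,n\in\mathcal N_B$. Then $\Pi c\Pi^\perp=n\Pi^\perp$. It follows that $\Pi^\perp n\Pi^\perp=0$ and $\Pi(c-n)\Pi^\perp=0$. By (O2) applied to $(c-n)^*$, we have $c-n\in Z$. This proves the claim.

In particular, $\mathcal R$ is a $*$-algebra. We must show that $\mathcal R=\mathcal N_B$.

**Step 2: the support of $T$.** Let $f\in\mathcal N_B$ be the projection onto the closed span of $\pi(\mathcal A)T\mathcal H$. For $n\in\mathcal N$, we have $nT=0$ if and only if $nf=0$.

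From $Tf^\perp=0$ we get $P_j^\perp\Pi f^\perp P_j=0$ for all $j$. By (O3), $\Pi f^\perp$ lies in $\mathcal N$, and so does its adjoint. Then (O1) gives $f^\perp\Pi=f^\perp$. By (O2), $f^\perp\in Z$.

**Step 3: symmetric elements.** Let $h\in\mathcal N_B$ be positive and invertible, and take $v$ from Lemma 3.4. The contraction $v$ is isometric on the range of $|Th|$, so $(1-v^*v)|Th|=0$. Consequently
$$(1-v^*v)hT=0,\qquad(1-vv^*)Th=0.$$
Since $f\in Z$ and $h$ is invertible, we get $v^*vf=vv^*f=f$. After replacing $v$ by $vf+f^\perp$, we may assume that $v$ is unitary.

The operator $v^*Th=|Th|$ is self-adjoint. Hence $c=vh^{-1}\in\mathcal N_B$ satisfies
$$c^*T=Tc,\qquad c^*c=h^{-2}.$$
We will prove that $c\in\mathcal R$. Then $h^{-2}\in\mathcal R$ by Step 1. The elements $h^{-2}$ span $\mathcal N_B$, so this will finish the proof.

**Step 4: $c\in\mathcal R$.** Put $\|\eta\|_T=\langle T\eta,\eta\rangle^{1/2}$. Since $c^*T=Tc$, Cauchy–Schwarz gives $\|c\eta\|_T^2\le\|c^2\eta\|_T\|\eta\|_T$. Iterating,
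$$\|c\eta\|_T\le\|c^{2^n}\eta\|_T^{2^{-n}}\|\eta\|_T^{1-2^{-n}}.$$
Letting $n\to\infty$ gives Reid's inequality $\|c\eta\|_T\le\|c\|\|\eta\|_T$. For $\eta\in P_j\mathcal H$, it reads
$$\|P_j^\perp\Pi c\eta\|\le\|c\|\,\|P_j^\perp\Pi\eta\|.$$
So there are operators $Y_j$ on $P_j^\perp\mathcal H$, of norm at most $\|c\|$, such that
$$Y_jP_j^\perp\Pi P_j=P_j^\perp\Pi cP_j\qquad(j\in I).\tag{4.1}$$
We take $Y_j$ to vanish on the orthogonal complement of the range of $P_j^\perp\Pi P_j$. It then commutes with $A$ and $\tilde B$.

Given any bounded $A$-linear family satisfying (4.1), put $Y=\sum_i\Lambda_i(Y_i)\in\mathcal D$. Let $i\ne j$. For $m\in\mathcal B_i$ we have $m^*P_j=P_im^*P_j$, and $m^*$ commutes with $\Pi$ and $c$. Therefore
$$YP_i\Pi P_j=\sum_{m\in\mathcal B_i}mY_iP_i^\perp\Pi P_im^*P_j
=\sum_{m\in\mathcal B_i}mP_i^\perp m^*\Pi cP_j=P_i\Pi cP_j.$$
Summing over $i\ne j$ shows that the family $(P_j^\perp Y)_j$ again satisfies (4.1).

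By induction, the same holds with $Y$ replaced by any $\alpha^r(Y)$. It therefore holds for $b=\mathcal E(Y)$, which lies in $\mathcal N_B$ for our choice of the $Y_j$. Thus $P_j^\perp(b\Pi-\Pi c)P_j=0$ for all $j$. By (O3), $b\Pi-\Pi c\in\mathcal N_B$, so $c\in\mathcal R$. ∎

**Proposition 4.2.** *There is a projection $z\in Z$ such that $\mathcal N_Bz^\perp=Zz^\perp$ and the following holds. There is an $M_{\rm alg}$-$B$-bimodular identification $z\mathcal H=zH\oplus zH$ under which*
$$\pi=\pi_+\oplus\pi_-,\qquad\mathcal N_Bz=\{\operatorname{diag}(a,b):a,b\in Zz\},\qquad\iota=\binom{t^{1/2}}{(1-t)^{1/2}},$$
*where $t\in Z$ and $0\le t\le z$.*

*Proof.* For a projection $e\in\mathcal N_B$, let $z(e)\in Z$ be the support of
$$\omega(e)(1-\omega(e))=\iota^*e\Pi^\perp e\iota.$$
By (O2), $ez(e)^\perp\in Z$. Take a maximal family of projections $e_n\in\mathcal N_B$ with nonzero, mutually orthogonal $z(e_n)$. Put
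$$e=\sum_ne_nz(e_n),\qquad z=z(e),\qquad t=\omega(e).$$
By maximality, every projection of $\mathcal N_Bz^\perp$ lies in $Z$. This is the first assertion.

Now cut everything by $z$, so that $t(1-t)$ is injective. We have $\Pi e\Pi=t\Pi$. By Proposition 4.1, $\Pi^\perp e\Pi^\perp=s\Pi^\perp$ for some $s\in Z$. The relation $e^2=e$ gives $(t+s-1)\Pi^\perp e\Pi=0$, so $s=1-t$. Hence
$$e\Pi+\Pi e=e+\Pi-(1-t).$$
Compressing by $e$ and by $e^\perp$ gives $e\Pi e=te$ and $e^\perp\Pi e^\perp=(1-t)e^\perp$.

Thus $(e\iota)^*(e\iota)=t$ and $(e\iota)(e\iota)^*=te$. So the polar part of $e\iota$ is a bimodular unitary from $H$ onto $e\mathcal H$. Likewise, the polar part of $e^\perp\iota$ is a bimodular unitary onto $e^\perp\mathcal H$. This gives the identification and the formulas for $\pi$ and $\iota$.

The algebra $\mathcal N_B$ is contained in $M_2(Z)$ and contains the diagonal. If $a$ is the $(1,2)$ entry of one of its elements, then
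$$\begin{pmatrix}-a(1-t)^{1/2}&at^{1/2}\\0&0\end{pmatrix}$$
lies in $\mathcal N_B$ and kills $\iota$. By (O1), $a=0$. So $\mathcal N_B$ is diagonal. ∎

### Proof of Theorem C

Choose $\Phi_n\in\mathcal C^B$, $n\ge1$, whose restrictions to $\mathcal A$ are dense among all restrictions of elements of $\mathcal C^B$. Apply the preceding results to $\Phi=\sum_n2^{-n}\Phi_n$. For $s\in Z$ with $0\le s\le z$, define on $\mathcal A$
$$\Psi_s=z^\perp\Phi+s\pi_++(z-s)\pi_- .$$

The Radon–Nikodym derivative $h_n$ of $\Phi_n|_{\mathcal A}$ commutes with $\tilde B$ by uniqueness, and $\omega(h_n)=1$. Proposition 4.2 then shows that $\Phi_n|_{\mathcal A}$ has the form $\Psi_s$. The set of all $\Psi_s$ is point-weak$^*$ compact. Hence **every element of $\mathcal C^B$ restricts to some $\Psi_s$.**

We have $\Psi_s=\kappa_s^*\pi(\cdot)\kappa_s$, where the isometry $\kappa_s$ equals $\iota$ on $z^\perp H$ and $\binom{s^{1/2}}{(1-s)^{1/2}}$ on $zH$. By Lemma 3.2, the algebras
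$$L_+=\operatorname{Stab}(\Psi_z)\cap\{z\}',\qquad L_-=\operatorname{Stab}(\Psi_0)\cap\{z\}',\qquad L=\operatorname{Stab}(\Psi_{z/2})\cap\{z\}'$$
are amenable. They contain $B$, and they coincide under $z^\perp$.

Let $\Sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ on $z\mathcal H$. We need two facts.

First, $\mathcal E(\Sigma)=0$. Indeed, $\mathcal E$ is $\mathcal N$-bimodular, so $\mathcal E(\Sigma)$ lies in $\mathcal N_Bz$ and has zero diagonal entries.

Second, let $y$ be the support of $s(1-s)$. Then $\kappa_s(yH)$ is cyclic for $\pi$ on $y\mathcal H$. Indeed, the projection onto the subspace it generates lies in $\mathcal N_By$. It is therefore diagonal, and so it equals $y$.

*Proof of (a).* On $z\mathcal H$ we have $\kappa_{z/2}\kappa_{z/2}^*=\frac12(1+\Sigma)$. Lifting therefore gives an anti-isomorphism from $Lz$ onto $z\mathcal Nz\cap\{\Sigma\}'$. The unitary $\operatorname{diag}(1,-1)\in z\mathcal Nz$ anticommutes with $\Sigma$, so it normalizes this algebra.

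The elements it fixes are exactly the operators $\operatorname{diag}(\rho(x),\rho(x))$ with $x\in(L_+\cap L_-)z$. Let $\gamma$ be the corresponding automorphism of $Lz$, extended by the identity on $Lz^\perp$.

*Proof of (b).* Let $Q\supset B$ be amenable. Since $\varnothing\ne\mathcal C^Q\subset\mathcal C^B$, we have $Q\subset\operatorname{Stab}(\Psi_s)$ for some $s$. Use the partition
$$z^\perp,\qquad y_+=1_{\{1\}}(s),\qquad y_-=z1_{\{0\}}(s),\qquad y=1_{(0,1)}(s).$$
The corner $z^\perp Qz^\perp$ lies in all three algebras, and $y_\pm Qy_\pm\subset L_\pm$.

For the last corner, cut everything by $y$ and put $d=\operatorname{diag}(s,1-s)$. Then
$$\kappa_s=d^{1/2}\binom11,\qquad\kappa_s\kappa_s^*=d+\sqrt{s(1-s)}\,\Sigma.$$
An element $x\in yQy$ lifts, with respect to $\kappa_s$, to an operator $\tilde x\in\mathcal N$ commuting with $\kappa_s\kappa_s^*$. So $\tilde x$ also commutes with $\mathcal E(\kappa_s\kappa_s^*)=d$. Since $d$ is injective, the relation $\tilde x\kappa_s=\kappa_s\rho(x)$ gives
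$$\tilde x\binom11=\binom11\rho(x).$$
The same holds for $x^*$. Hence $\rho(x)$ commutes with $\binom11^*\pi(\cdot)\binom11=\pi_++\pi_-$. Thus $x\in L$. ∎

## 5. Subalgebras of the vertex algebras

We now treat subalgebras that do lie in some $M_i$. For a nonzero projection $p\in A$, call $C\subset pAp$ **large** if, for every $i$, no nonzero positive operator on $L^2(M_i^\circ)p$ commutes with $A$ and $\rho(C)$ and has finite $\operatorname{Tr}_A$.

Part (a) below is a case of the theorem of Boutonnet and Houdayer [BH]. Part (b) extends the main theorem of [KEP] from lamplighter groups to all admissible decompositions. This includes the case of arbitrary mixing masas, which was suggested there.

**Proposition 5.1.** *Let $C\subset Q\subset pMp$ with $Q$ amenable.*

- *(a) If $p\in M_i$, $C\subset pM_ip$ and $C\not\prec_{M_i}A$, then $Q\subset M_i$.*
- *(b) If $C\subset pAp$ is large, there are projections $z_i\in C'\cap pAp$ with sum $p$ such that $Q\subset\bigoplus_iz_iM_iz_i$.*

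*Proof.* Take $H=L^2(M)p$ and $\Phi\in\mathcal C^Q$, and let $(\pi,\mathcal H,\iota)$ dilate $\Phi|_{\mathcal A}$. If $(m)$ is a basis of $M_i$ over $A$, then $\sum_m mP_i^\perp m^*\le1$ by (2.2). By (2.1), the compression of $\Phi(F_i^\perp)$ to $L^2(M_i)p$ has trace at most $1$. It commutes with $A$ and $\rho(C)$.

(a) This compression vanishes, so $\iota(M_ip)\subset P_i\mathcal H$. Let $w$ be a reduced word that begins in $M_l$ and does not end in $M_i$. Then $wM_ip\subset F_lL^2M$, and $\iota(wM_ip)\subset P_l\mathcal H$ by (2.3). These spaces, together with $M_ip$, span a dense subspace of $H$. Hence $\Phi(F_j)=F_j|_H$ for $j\ne i$.

For $x\in Q$, $m\in M_i$ and $j\ne i$, it follows that
$$F_j(mx)=\Phi(F_j)(mx)=\big(\Phi(F_j)(mp)\big)x=0.$$
So $x$ is orthogonal to the spaces $M_iF_jL^2M$ for $j\ne i$. These span $L^2M\ominus L^2M_i$, and therefore $x\in M_i$.

(b) The compression to $L^2(M_i^\circ)p$ vanishes, so $\iota(M_i^\circ p)\subset P_i\mathcal H$ for every $i$. By (2.3), $\Phi(F_j)=F_j$ on $H\ominus L^2(A)p$. Thus $\Phi(F_j)$ preserves $L^2(A)p$. It acts there as $\rho(a_j)$, where $a_j\in C'\cap pAp$ is positive and $\sum_ja_j\le p$.

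Let $x\in Q$. For $m\in M_i^\circ$ and $j\ne i$, we again have $\Phi(F_j)(mx)=0$. Hence $F_j(mx)=0$. So $x$ is orthogonal to all reduced words of length at least two. We can therefore write $x=E_A(x)+\sum_jx_j$ with $x_j\in M_j^\circ$.

The identity $\Phi(F_j)x=(\Phi(F_j)p)x$ now reads
$$E_A(x)a_j+x_j=a_jx.$$
Comparing components, we see that $E_A(x)$ commutes with $a_j$ and that $x_j=a_jx_j$.

The projections $z_j=1_{\{1\}}(a_j)$ are mutually orthogonal and commute with $E_A(x)$, and $x_j=z_jx_j$. Applying this to $x^*$ gives $x_j=z_jx_jz_j$. Finally, add $p-\sum_jz_j$ to one of the $z_j$. ∎

From now on $M$ is admissible. In case (M), every diffuse $C\subset pAp$ is large. In case (S), $C=Ap$ is large.

To see this, fix $i$. There are $u_n\in\mathcal U(C)$ with $\|E_A(xu_ny)\|_2\to0$ for all $x,y\in M_i^\circ$. In case (M) this follows from the definition. In case (S) it is the weak asymptotic homomorphism property of singular masas [SSWW]. For $x\in M_i^\circ$, the bounded sequence $\rho(xu_n)e_A\rho(xu_n)^*$ then tends weakly to $0$. So for an operator $d$ as in the definition of largeness,
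$$\langle d(xp),xp\rangle=\langle d(xu_n),xu_n\rangle=\operatorname{Tr}_A\big(d\,\rho(xu_n)e_A\rho(xu_n)^*\big)\to0.$$
Thus $d=0$. In particular, $pAp$ is large in both cases.

**Corollary 5.2.** *Let $M$ be admissible and let $C\subset pAp$ be large.*

1. *Every unitary of $pMp$ that normalizes $C$ lies in $A$. In particular, $A'\cap M\subset A$ and $M$ is a II$_1$ factor.*
2. *$M_i\not\prec_{M_i}A$ for every $i$.*
3. *The maximal amenable subalgebras of $pMp$ that contain $C$ and are factors are exactly the algebras $pM_ip$. They are pairwise distinct.*

*Proof.* (1) If $u$ normalizes $C$, then $C$ and $u$ generate an amenable algebra. By Proposition 5.1(b), $u=E_A(u)+\sum_ju_j$ with $u_j\in M_j^\circ p$. We have $u_jc=(ucu^*)u_j$ for $c\in C$. So $\overline{Au_j}$ is an $A$-$C$-bimodule of finite $A$-dimension, and largeness gives $u_j=0$. Taking $C=A$, we find that the center of $M$ lies in $A\cap M_i'=\mathbb C$.

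(2) A nonzero $A$-$M_i$-subbimodule of $L^2M_i$ has the form $fL^2M_i$ for a projection $f\in A'\cap M_i$. By (1), $f$ is central in $A$. If this bimodule has finite $A$-dimension, largeness of $A$ gives $fM_i^\circ=0$. Then $fM_if^\perp=0$, so $f=1$ and $M_i=A$. This is excluded by admissibility.

(3) Suppose $pM_ip\subset Q\subset pMp$ with $Q$ amenable, and take $(z_l)$ from Proposition 5.1(b). The $z_l$ lie in the factor $pM_ip$ and commute with it. So $z_l=p$ for one index $l$. If $l\ne i$, then $pM_ip\subset M_i\cap M_l=A$, contradicting (2). Hence the algebras $pM_ip$ are maximal amenable and distinct.

Conversely, a maximal amenable $Q\supset C$ must equal $\bigoplus_lz_lM_lz_l$. This is a factor only when there is a single nonzero summand. ∎

## 6. Recovering the decomposition

A **book** in a II$_1$ factor $N$ consists of a subalgebra $B$ with $B'\cap N\subset B$, together with subfactors $Q_j\supset B$, called the **pages**, such that:

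- each $Q_j$ is a maximal amenable subalgebra of $N$;
- $Q_j\not\prec_{Q_j}B$ for all $j$;
- $Q_j\cap Q_l=B$ for $j\ne l$.

The condition $B'\cap N\subset B$ forces $B$ to be diffuse. When $B$ is a masa, the second bullet is automatic. By Corollary 5.2, an admissible decomposition is a book.

Cutting a book by a nonzero projection $e\in B$ gives a book in $eNe$. Only maximality needs comment. Suppose $eQ_je\subset D\subset eNe$ with $D$ amenable. Choose partial isometries $w_1=e,w_2,\dots,w_n\in Q_j$ with $w_a^*w_a\le e$ and $\sum_aw_aw_a^*=1$. Then $\sum_{a,b}w_aDw_b^*$ is an amenable von Neumann algebra containing $Q_j$. So $D=eQ_je$.

**Theorem 6.1.** *Let $M$ be admissible, and let $(B,(Q_j)_{j\in J})$ be a book in $qMq$ with $|J|\ge3$. There are an injection $\sigma:J\to I$ and a nonzero partial isometry $v\in M$, with $v^*v\in B$ and $p=vv^*\in A$, such that*
$$vBv^*=pAp,\qquad vQ_jv^*=pM_{\sigma(j)}p\quad(j\in J).$$
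*In particular, the largest number of pages of a book in $M$ is $|I|$.*

*Proof.* **Step 1: $B\prec_M M_i$ for some $i$.** Suppose not, and apply Theorem C to three pages $Q_1,Q_2,Q_3$. Refining the three partitions, we find a nonzero central projection $y\in B$ such that each $yQ_jy$ lies in one of $yL_+y$, $yL_-y$, $yLy$.

These inclusions are equalities by maximality, and the three corners $yQ_jy$ are distinct. After relabeling,
$$yQ_1y=yL_+y,\qquad yQ_2y=yL_-y,\qquad yQ_3y=yLy.$$
So $By=yQ_1y\cap yQ_2y$ is the fixed point algebra of $\gamma$ on $yQ_3y$, and $E_{By}=\frac12(\mathrm{id}+\gamma)$ there.

By the second condition on a book, there are unitaries $u_n\in yQ_3y$ with $\|E_{By}(u_nx)\|_2\to0$ for all $x\in yQ_3y$. Taking $x=y$ gives $\|\gamma(u_n)+u_n\|_2\to0$. Now take $x\ne0$ with $\gamma(x)=-x$. Then $\|E_{By}(u_nx)\|_2\to\|x\|_2\neq0$, a contradiction.

**Step 2: $B\prec_M A$.** Suppose not. Take $\theta:eBe\to rM_ir$ and $v\in rMe$ witnessing $B\prec_M M_i$. We may assume that $r$ is the support of $E_{M_i}(vv^*)$. Then $\theta(eBe)\not\prec_{M_i}A$, since otherwise composing the intertwiners would give $B\prec_M A$ [Va1, Remark 3.8].

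We have $v^*v\in(eBe)'\cap eMe\subset B$. The projection $vv^*$ commutes with $\theta(eBe)$, so together they generate an amenable algebra. By Proposition 5.1(a), $vv^*\in M_i$.

Hence $vBv^*=\theta(eBe)vv^*$ lies in $M_i$ and does not intertwine into $A$. Proposition 5.1(a) now gives $vQ_jv^*\subset M_i$ for all $j$. By maximality, all the algebras $vQ_jv^*$ equal $vv^*M_ivv^*$. This is impossible, because the pages of a book are distinct.

**Step 3: conjugating a corner of $B$ onto a large subalgebra.** Take $\theta:eBe\to rAr$ and $v\in rMe$ witnessing $B\prec_M A$. Again $v^*v\in B$. The projection $f=vv^*$ lies in $D=\theta(eBe)'\cap rMr$.

In case (M), the algebra $\theta(eBe)$ is diffuse and hence large. By Corollary 5.2(1), $p:=f$ lies in $A$. So $vBv^*=\theta(eBe)p$ is a diffuse, and thus large, subalgebra of $pAp$.

In case (S), we follow the proof of [Po1, Theorem A.1]. The algebra $vBv^*=\theta(eBe)f$ is abelian and contains its relative commutant in $fMf$. Therefore $fDf=vBv^*$, and $f$ is an abelian projection of $D$.

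An abelian projection in a finite von Neumann algebra is equivalent to a projection in any given masa. Since $Ar$ is a masa of $D$, there is $w\in D$ with $w^*w=f$ and $p:=ww^*\in A$. Then $pDp$ is abelian and contains $Ap$, so it equals $Ap$. After replacing $v$ by $wv$, we have $vBv^*=Ap$, which is large.

**Step 4.** In both cases, Corollary 5.2(3) gives $vQ_jv^*=pM_{\sigma(j)}p$ for some index $\sigma(j)$. The map $\sigma$ is injective because the pages are distinct. Intersecting two pages gives $vBv^*=pAp$. ∎

### Proof of Theorem A

(1) Suppose $|J|\ge3$. Choose a nonzero projection $y\in B$ with $t\tau(y)\le1$. Then $yNy$ is isomorphic to a corner $qMq$, and it contains a book with $|J|$ pages. Theorem 6.1 gives $|J|\le|I|$. This inequality is trivial when $|J|=2$. By symmetry, $|I|=|J|$.

(2) The same application of Theorem 6.1 gives the isomorphism of corners. The map $\sigma$ is surjective by Corollary 5.2(3), applied to both $eNe$ and $pMp$.

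(3) By Corollary 5.2(1), $A\subset M$ and $B\subset N$ are singular masas. Exchanging $M$ and $N$ if necessary, we may assume that $t\le1$. Use $\varphi$ to identify $N$ with $qMq$, where $\tau(q)=t$.

Let $\mathcal V$ be the set of partial isometries $v\in M$ such that
$$v^*v\in B,\qquad vv^*\in A,\qquad vBv^*=Avv^*.$$
For $v,w\in\mathcal V$, the partial isometry $v^*w\in N$ lies in the normalizing groupoid of $B$. Every element of this groupoid is a normalizing unitary times a projection of $B$. By singularity, $v^*w\in B$.

Take a maximal family $(v_n)$ of nonzero elements of $\mathcal V$ with mutually orthogonal initial projections $e_n$. Theorem 6.1 applies to every corner of the book $(B,(N_j))$, so $\sum_ne_n=q$. For $n\ne m$ we have $v_n^*v_m\in e_nBe_m=0$. Hence $u=\sum_nv_n$ belongs to $\mathcal V$ and satisfies $u^*u=q$.

Put $p=uu^*$, so that $uBu^*=Ap$. By Corollary 5.2(3), there is a bijection $\sigma$ with $uN_ju^*=pM_{\sigma(j)}p$ for all $j$. In particular, the algebras $pM_ip$ generate $pMp$.

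Suppose $p\ne1$, and fix indices $i\ne l$. Since $M_i$ and $M_l$ are factors, we can choose $x\in pM_ip^\perp$ and $y\in p^\perp M_lp$ with $xy\ne0$. As $A$ is abelian, $xy$ is a reduced word, and $E_A(x'^*x)=0$ for all $x'\in pM_ip$.

It follows that $xy$ is orthogonal to $A$ and to every reduced word whose letters lie in the spaces $pM_r^\circ p$, $r\in I$. So $xy$ is a nonzero element of $pMp$ orthogonal to the algebra generated by the $pM_rp$. This is a contradiction.

Therefore $p=1$. Then $q=1$ and $t=1$, and $u$ is the required unitary. ∎
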